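\documentclass[leqno,11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innerthmrep}{Theorem}
\newenvironment{thmrep}[1]{\renewcommand\theinnerthmrep{#1}\innerthmrep}{\endinnerthmrep}
\newtheorem{innercorrep}{Corollary}
\newenvironment{correp}[1]{\renewcommand\theinnercorrep{#1}\innercorrep}{\endinnercorrep}
\numberwithin{equation}{section}

\def\EE{\mathbb{E}}\def\HH{\mathbb{H}}\def\NN{\mathbb{N}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}\def\cP{\mathcal{P}}\def\cT{\mathcal{T}}
\def\eps{\varepsilon}\def\PSL{\mathrm{PSL}}

\begin{document}

\title{\bfseries The Ehrenpreis conjecture\\ for hyperbolic surfaces with cusps}
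\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Finite covers of cusped hyperbolic surfaces are constructed from randomly rounded Farey tessellations. It is shown that every cusped surface of finite area has a finite cover that is almost isometric to a surface from the model of Brooks and Makover. This proves the Ehrenpreis conjecture for punctured Riemann surfaces.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The random surfaces of Brooks and Makover \cite{BM} come in two versions. Gluing ideal triangles without shear according to a pairing $\omega$ of their sides produces a surface $S_O(\omega)$ with cusps, and filling in the cusps produces a closed surface $S_C(\omega)$. The geometry of $S_O(\omega)$ is completely explicit. This is the basis of the Poisson limit theorems for the length spectrum proved by Petri \cite{Petri} and by Petri and Th\"ale \cite{PT}.

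The closed surfaces owe their claim to be typical to Bely\u{\i}'s theorem \cite{Belyi}, which makes them dense in every moduli space. As is pointed out in \cite{PT}, the analogue for the cusped surfaces fails, because each moduli space contains only finitely many of them. In this paper we show that density is restored once one passes to finite covers.

This is a form of an older question. The Ehrenpreis conjecture \cite{Ehrenpreis} asserts that two hyperbolic Riemann surfaces of finite type, both closed or both punctured, have finite unbranched covers that are related by a quasiconformal map of dilatation arbitrarily close to $1$. Kahn and Markovic \cite{KM15} proved it for closed surfaces. For punctured surfaces they obtained a version for the normalized Weil-Petersson distance \cite{KM08}, which controls the distortion on average. The conjecture itself is recorded as open in this case in \cite{FKM}, and to our knowledge it has remained so.

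Our results are stated formally in Section \ref{sec:result}. All covers are connected and, unless we say otherwise, unbranched.

\begin{thmrep}{\ref{thm:main}}
Let $S$ be a hyperbolic surface of finite area with at least one cusp and let $\eps>0$. Then there are a finite cover $S'$ of $S$, a pairing $\omega$ and an orientation preserving $(1+\eps)$-bi-Lipschitz homeomorphism $S'\to S_O(\omega)$.
\end{thmrep}

Any two connected surfaces $S_O(\omega)$ have a common finite cover, so the conjecture follows.

\begin{correp}{\ref{cor1}}
Any two hyperbolic surfaces of finite area with cusps have, for every $\eps>0$, finite covers that are $(1+\eps)$-quasiconformally equivalent.
\end{correp}

The theorem also gives a combinatorial description of the entire length spectrum of the cover. Recall that a closed geodesic on $S_O(\omega)$ determines a word in the matrices $L=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $R=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$, which records its left and right turns.

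\begin{correp}{\ref{cor2}}
Every closed geodesic on $S'$ has length within a factor $1+\eps$ of $2\cosh^{-1}(\mathrm{tr}(w)/2)$, where $w$ is the word of the corresponding geodesic on $S_O(\omega)$.
\end{correp}

Filling in the cusps, we obtain an approximate version of Bely\u{\i}'s theorem with prescribed branching.

\begin{correp}{\ref{cor3}}
Let $Y$ be a compact Riemann surface and $P\subset Y$ a finite non-empty set such that $Y\setminus P$ is hyperbolic. For every $\eps>0$ some finite cover of $Y$, branched only over $P$, is $(1+\eps)$-quasiconformally equivalent to a Bely\u{\i} surface, by a map that takes the full preimage of $P$ onto the full preimage of $\{0,1,\infty\}$.
\end{correp}

There is a counterpart of these statements in graph theory. By Leighton's theorem \cite{Leighton}, two finite graphs with the same universal cover have a common finite cover. Such covers can be assembled from local pieces whose multiplicities solve a system of linear gluing equations. Bowen \cite{Bowen} used equations of this kind to perturb finite index subgroups of free groups into lattices, and they also underlie \cite{KM08,KM15}. Our pieces are ideal triangles with vertices at the cusps of $S$. The idea of obtaining them by moving the vertices of a random Farey tessellation to nearby cusps comes from \cite{KM08}. For other uses of randomness in the construction of surfaces we refer to \cite{GPY,LiuPetri} and to the survey \cite{PetriSurvey}.

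Cusps are a known obstacle for such constructions; see Kahn and Wright \cite{KW} for the situation in dimension three. In our problem every vertex of the tessellation has to become a cusp of $S$, and every cusp of $S$ has to become a vertex. The two requirements interact wherever a horoball of one kind reaches deep into a horoball of the other kind. These overlaps have to be matched exactly. We achieve this by choosing the horoball sizes on each side according to the cusp geometry of the other side, so that the two counts of the deepest overlaps become the same convolution.

The resulting multiplicities solve the gluing equations exactly in the cusps and approximately on a fixed compact set. In \cite{KM15} errors of this type are corrected by means of the good pants homology. We use linear programming duality instead, together with the method of random fillings, which goes back to Linial and Meshulam \cite{LM} and Gromov \cite{Gromov}. The argument does not provide a bound on the degree of the cover.

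Section \ref{sec:geom} contains the geometric background and reduces the theorem to the gluing equations. Section \ref{sec:prob} develops the filling inequalities. The random construction and the proofs of the main results are in Section \ref{sec:result}.

\section{Geometric background: Gluing ideal triangles}\label{sec:geom}

Throughout, $S=\Gamma\backslash\HH^2$ is a connected oriented hyperbolic surface of finite area with at least one cusp. The group $\Gamma<G:=\PSL_2(\RR)$ is then free of finite rank. We fix $0<\eps\le 1/100$.

\subsection{Hyperbolic geometry}

The group $G$ acts linearly on $V:=(\RR^2\setminus\{0\})/\{\pm1\}$ and preserves the Lebesgue measure. Following Penner \cite{Penner}, we use vectors to represent horocycles. The \emph{base point} of $v=\pm(a,c)$ is $[v]:=a/c\in\partial\HH^2$. We let $H_{e_1}$ be the line $\{\Im=1\}$, oriented from left to right, and put $H_{gv}:=gH_v$. The vectors whose horocycle meets a given compact set form a compact subset of $V$.

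An \emph{edge} is an ordered pair $(v,w)$ with $[v]\ne[w]$. We put $\lambda(v,w):=|\det(v,w)|$. The \emph{foot} $f(v,w)$ is the point where the geodesic joining $[v]$ to $[w]$ meets $H_v$. The distance between $f(v,w)$ and $f(w,v)$ is $2|\log\lambda(v,w)|$.

A \emph{triangle} is a triple $T=(v_0,v_1,v_2)$, up to cyclic permutation, whose base points are distinct and in the same cyclic order as $\infty,0,1$. Its \emph{sides} are the edges $(v_i,v_{i+1})$. Its \emph{corner} at $v_i$ is the closed arc of $H_{v_i}$ from $f(v_i,v_{i+1})$ to $f(v_i,v_{i-1})$. This arc is positively oriented and has length
$$\frac{\lambda(v_{i-1},v_{i+1})}{\lambda(v_i,v_{i-1})\,\lambda(v_i,v_{i+1})}\,.$$
The standard triangle is $T_0:=(e_1,e_2,e_1+e_2)$. Every triangle with a marked first vertex arises in a unique way by rescaling the three vertices of $gT_0$ for some $g\in G$.

An edge is \emph{$s$-good} if $|\log\lambda|\le s$, and a triangle is $s$-good if its sides are. We abbreviate $3\eps$-good to \emph{good}. The union of the three corners of a good triangle, which we call its \emph{hub}, has diameter less than $2$.

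Every parabolic fixed point of $\Gamma$ is the base point of a unique vector $q=ge_1$ such that its stabilizer $\Gamma_q$ is generated by $\gamma_q:=g\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)g^{-1}$. Let $\cP$ be the set of these vectors. It is a discrete closed subset of $\RR^2/\{\pm1\}$, and its finitely many orbits correspond to the cusps of $S$. Put $y_q(\zeta):=\Im(g^{-1}\zeta)$. We need the following standard facts.
\begin{itemize}
\item[-] The horoballs $\{y_q>1\}$ are pairwise disjoint. Equivalently, $\lambda(p,q)\ge1$ for distinct $p,q\in\cP$.
\item[-] The sets $\{\max_q y_q\le y\}$ are compact modulo $\Gamma$, and $\max_q y_q\ge y_0$ for a constant $y_0>0$.
\item[-] Every homomorphism $\chi:\Gamma\to\RR$ satisfies
\begin{equation}\label{eq:periph}
\sum_{q\in\Gamma\backslash\cP}\chi(\gamma_q)=0\,,
\end{equation}
since the peripheral loops together bound the compact core of $S$.
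\end{itemize}

When we work at a fixed $q$, we conjugate so that $q=e_1$. A vector with finite base point $z$ is then written $v=(zc,c)$ with $c=\lambda(q,v)>0$. We call $c$ its \emph{denominator}; the multiples of $q$ have denominator $0$. In the coordinates $(z,c)$ the Lebesgue measure is $c\,dz\,dc$. For $v=(zc,c)$ and $w=(z'c',c')$ one has
\begin{equation}\label{eq:coord}
\lambda(v,w)=cc'|z-z'|\qquad\text{and}\qquad y_q(f(v,w))=\big(c^2+c'^2/\lambda(v,w)^2\big)^{-1}.
\end{equation}

\subsection{The model of Brooks and Makover}

Let $\Omega_N$ be the set of pairings of the $6N$ sides of $2N$ oriented ideal triangles. For $\omega\in\Omega_N$, the surface $S_O(\omega)$ is obtained by gluing paired sides without shear, compatibly with the orientations. If each triangle is regarded as a copy of $T_0$, then gluing without shear means that the horocycles match across each side.

The \emph{Farey tessellation} $\cF$ consists of the triangles $gT_0$ with $g\in\PSL_2(\ZZ)$. Its vertices are the primitive integer vectors. The triangulation of a connected surface $S_O(\omega)$ develops onto $\cF$, so $S_O(\omega)=\Lambda\backslash\HH^2$ for a subgroup $\Lambda<\PSL_2(\ZZ)$ of finite index.

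\subsection{Balanced weights and covers}

A \emph{label set} is a union $\cL$ of finitely many $\Gamma$-orbits of positive multiples of vectors in $\cP$. Let $\cE$ and $\cT$ be the sets of good edges and good triangles with vertices in $\cL$. The vectors that form a good edge with a given label fill a strip, which is compact modulo the stabilizer of that label. Hence $\Gamma\backslash\cE$ and $\Gamma\backslash\cT$ are finite. As $\Gamma$ is torsion-free, it acts freely on $\cE$ and $\cT$ and reverses no edge.

A \emph{weight} is a $\Gamma$-invariant function $\nu:\cT\to[0,\infty)$, extended by zero to all other triples. Its \emph{boundary} is
$$\partial\nu(v,w):=\sum_{u}\nu(v,w,u)-\sum_u\nu(w,v,u)\,,$$
and $\nu$ is \emph{balanced} if $\partial\nu=0$. Its \emph{flow} $J_v(\zeta)$ at a point $\zeta\in H_v$ is the total weight of the triangles whose corner at $v$ contains $\zeta$. Statements about flows always disregard the discrete set of feet.

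The second half of the next proof is the observation on pinched $\lambda$-lengths of Penner and \v{S}ari\'c \cite{PS}.

\begin{lemma}\label{lem:glue}
If some label set carries a non-zero balanced weight, then $S$ has a finite cover that is $(1+C\eps)$-bi-Lipschitz to some $S_O(\omega)$ by an orientation preserving map. Here $C$ is an absolute constant.
\end{lemma}

\begin{proof}
The balance equations have integer coefficients, so we may assume that $\nu$ is integer valued. Take $\nu(T)$ copies of the ideal triangle spanned by $T$, for one $T$ in each orbit. For each edge $(v,w)$, as many of their sides lie in the orbit of $(v,w)$ as in the orbit of $(w,v)$. Pair these sides and glue them by the corresponding elements of $\Gamma$. The result is a hyperbolic surface with a local isometry to $S$. The horocycles match across each side and hence close up around each vertex, so the surface is complete. Any component $S'$ is therefore a finite cover of $S$.

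Let $\omega$ be the pairing of the sides of $S'$. The horocycles $H_{2v_i}$ cut each triangle into a hexagon and three sectors. Each sector is isometric to $\{0\le x\le x_0,\ y\ge1\}$ with $x_0=\frac14e^{O(\eps)}$. We map it to the corresponding sector of $T_0$ by $(x,y)\mapsto(x/4x_0,y)$. The hexagon depends smoothly on the three values of $\lambda$. It can thus be mapped to the hexagon of $T_0$ by a $(1+C\eps)$-bi-Lipschitz homeomorphism of constant speed on each of its six sides. These maps agree along all common sides and together define the required homeomorphism $S'\to S_O(\omega)$.
\end{proof}

\subsection{Overview of known results}

For comparison we recall the closed case of the conjecture. It is not used in our proofs.

\begin{theorem}[\cite{KM15}]\label{thm:KM}
Any two closed hyperbolic surfaces have, for every $\eps>0$, finite covers that are $(1+\eps)$-quasiconformally equivalent.
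\end{theorem}

The proof in \cite{KM15} uses exponential mixing of the geodesic flow. The only dynamical input that we need is the following equidistribution theorem, without any rate. It is due to Veech; an effective version is proved in \cite{BNRW}.

\begin{theorem}[\cite{Veech}]\label{thm:veech}
There is a constant $\kappa>0$ such that for every bounded Jordan measurable set $B\subset V$,
$$\lim_{t\to0}t^2\,\big|\{p\in\cP: tp\in B\}\big|=\kappa\,\mathrm{Leb}(B)\,.$$
\end{theorem}

\section{Probabilistic background: Random fillings}\label{sec:prob}

\subsection{Obstructions and cocycles}

A \emph{cochain} is a real function $\alpha$ on a set of edges with $\alpha(w,v)=-\alpha(v,w)$. We write
$$d\alpha(v_0,v_1,v_2):=\alpha(v_0,v_1)+\alpha(v_1,v_2)+\alpha(v_2,v_0)\qquad\text{and}\qquad dF(v,w):=F(w)-F(v)\,.$$
For a weight $\nu$ and a $\Gamma$-invariant cochain $\alpha$ on $\cE$ we have
\begin{equation}\label{eq:stokes}
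\sum_{T\in\Gamma\backslash\cT}\nu(T)\,d\alpha(T)=\frac12\sum_{e\in\Gamma\backslash\cE}\partial\nu(e)\,\alpha(e)\,.
\end{equation}
Gordan's theorem \cite[Section 7.8]{Schrijver} says that a real matrix $M$ either has a non-zero non-negative vector in its kernel, or admits a vector $x$ such that all entries of $M^{\top}x$ are positive. By \eqref{eq:stokes} it takes the following form.

\begin{lemma}\label{lem:gordan}
If a label set carries no non-zero balanced weight, then there is a $\Gamma$-invariant cochain $\alpha$ on $\cE$ with $d\alpha>0$ on $\cT$.
\end{lemma}

To rule out such cochains we first look at all of $V$. Call two vectors \emph{adjacent} if $|\log\lambda(v,w)|<\eps/2$. This is an open condition. Any two vectors with distinct base points have a common neighbour, so the resulting graph is connected. We shall want to move the vertices of a walk independently, even if some of them coincide. For this reason we pass to $V^*:=V\times\NN$, where adjacency, and the meaning of the word `locally', depend on the first coordinate only.

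\begin{lemma}\label{lem:fill}
Every closed walk in $V^*$, viewed as a $1$-chain, is a finite real linear combination of boundaries of pairwise adjacent triples.
\end{lemma}

\begin{proof}
By linear algebra it suffices to show that a cochain $\alpha$ on the adjacent pairs, with $d\alpha=0$ on all such triples, is of the form $dF$.

The neighbours of any vector span a connected subgraph. Indeed, in the coordinates $(z,c)$ the neighbours of $e_1$ are the points with $|\log c|<\eps/2$. Each of them is adjacent to a point with $c=1$, and two such points are adjacent whenever $|z-z'|$ is close to $1$.

Let $w,w'$ be neighbours of $v$ and join them by a walk $w_0,\dots,w_k$ of neighbours of $v$. All the $w_i$ are adjacent to every $v'$ close to $v$. Summing $d\alpha(v',w_i,w_{i+1})=0$ over $i$ shows that $\alpha(\cdot,w)-\alpha(\cdot,w')$ is constant near $v$. So the functions $\alpha(\cdot,w)$ differ by locally constant functions on their common domains.

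Let $\widetilde V=\{(r,\theta)\}$ be the universal cover of $V$ in polar coordinates, with deck transformation $\theta\mapsto\theta+\pi$. By the above, there is a function $F$ on $\widetilde V\times\NN$ such that $\alpha(\cdot,w)+F$ is locally constant for every $w$. The deck transformation adds a constant $M$ to $F$.

The function $\alpha(v,w)-F(w)+F(v)$ is locally constant in each variable. The adjacent pairs with $0<\theta_w-\theta_v<\pi$ form a connected open set, so on this set the function equals a constant $k$. Both the walk $v,w,v$ and the boundary of a triangle lift to walks along such pairs, and both advance $\theta$ by $\pi$. Since $\alpha$ sums to zero along them, $2k+M=0$ and $3k+M=0$. Hence $k=M=0$ and $\alpha=dF$.
\end{proof}

\subsection{Filling inequalities}

Let $m=m_X$ be purely atomic measures on $V$, with finitely many atoms in each compact set, that converge vaguely to the Lebesgue measure as $X\to\infty$. We write $m(v)$ for the mass of an atom, and $m(e)$ and $m(T)$ for the product of the masses of the vertices of an edge or a triangle. For compact $Q\subset V$ put
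$$\|F\|_Q:=\sum_{v}m(v)|F(v)|\,,\qquad\|\alpha\|_Q:=\sum_{e}m(e)|\alpha(e)|\,,\qquad\|d\alpha\|_Q:=\sum_T m(T)|d\alpha(T)|\,.$$
The first sum is over the atoms in $Q$ and the second over the good edges in $Q$. The third is over the \emph{$\eps/2$-good} triangles in $Q$ only. We call a cochain on the good edges between atoms \emph{positive} if $d\alpha\ge0$ on all good triangles of atoms.

\begin{proposition}\label{prop:fill}
For every compact $Q\subset V$ there are a compact $Q'\subset V$ and a constant $C$ such that the following holds for all large $X$.
\begin{itemize}
\item[(a)] For every function $F$ there is a constant $F_0$ with $\|F-F_0\|_Q\le C\|dF\|_{Q'}$.
\item[(b)] For every positive cochain $\alpha$ there is a function $F$ with $\|\alpha-dF\|_Q\le C\|d\alpha\|_{Q'}$.
\end{itemize}
\end{proposition}

\begin{proof}
To \emph{sample} from a ball means to pick an atom in it with probability proportional to $m$. For large $X$, balls of a fixed radius in a fixed compact set have mass bounded above and away from zero.

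For each good edge $(v,w)$ in $Q$ there are two vectors $u^{\pm}$ with $\lambda(u^\pm,v)=\lambda(u^\pm,w)=1$. We name them so that $(v,w,u^+)$ and $(w,v,u^-)$ are triangles. Let $Q_1$ be a compact neighbourhood of $Q$ and of all these vectors.

Since the graph is connected and adjacency is open, we can partition $Q_1$ into finitely many sets $Q_j$ and choose closed balls $B_0,B_{j,1},\dots,B_{j,k_j}$ with the following property: every sequence of points from $B_0,B_{j,1},\dots,B_{j,k_j},\overline{Q_j}$ is a walk. For $v\in Q_j$ let $W_v$ be the random walk to $v$ whose other vertices are sampled independently from these balls.

For (a), let $F_0$ be the mean of $F$ on $B_0$. Then $F(v)-F_0$ is the expected sum of $dF$ along $W_v$. Take absolute values, multiply by $m(v)$ and sum over $v$. Each step of the walk contributes at most $C\|dF\|_{Q'}$.

For (b), let $F(v)$ be the expected sum of $\alpha$ along $W_v$, and put $\psi:=\alpha-dF$. Let $(v,w)$ be an $\eps/4$-good edge in $Q_1$. Then $\psi(v,w)$ is the expected sum of $\alpha$ along the closed walk formed by $W_v$, the edge $(v,w)$ and the reverse of $W_w$. Here we use the same starting point for $W_v$ and $W_w$ and sample all other vertices independently. The closed walks that occur lie in a compact family of closed walks of bounded length.

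Take a walk in this family and lift it to $V^*$, with a different index at each position. Lemma \ref{lem:fill} fills it, using finitely many auxiliary vertices. The same filling remains valid if the walk varies in a neighbourhood and the auxiliary vertices vary independently in small balls. We sample them from these balls. For every walk in the neighbourhood, the absolute value of the sum of $\alpha$ is then at most a constant times the expected sum of $|d\alpha|$ over the triples of the filling.

Now integrate over the neighbourhood with respect to the product of copies of $m$. The three vertices of each triple are separate variables, so each triple contributes at most $C\|d\alpha\|_{Q'}$. Finitely many neighbourhoods cover the family, and therefore
\begin{equation}\label{eq:inner}
\sum_{e\text{ in }Q_1,\ \eps/4\text{-good}}m(e)|\psi(e)|\le C\|d\alpha\|_{Q'}\,.
\end{equation}

Finally, let $(v,w)$ be any good edge in $Q$. If $u$ and $u'$ are atoms close to $u^+$ and $u^-$, then $d\psi=d\alpha\ge0$ gives
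$$-\psi(w,u)-\psi(u,v)\le\psi(v,w)\le\psi(v,u')+\psi(u',w)\,.$$
The four outer edges are $\eps/4$-good. Sample $u$ and $u'$ from balls of a fixed small radius, multiply by $m(v)m(w)$ and sum. By \eqref{eq:inner} this yields (b).
\end{proof}

\begin{corollary}\label{cor:fill}
Suppose that the measures $m$ are $\Gamma$-invariant. For every compact $Q\subset V$ and finite $\Sigma\subset\Gamma$ there are a compact $Q'$ and a constant $C$ such that the following holds for all large $X$. For every positive $\Gamma$-invariant cochain $\alpha$ there are a function $F$ on $V$ and a homomorphism $\chi:\Gamma\to\RR$ with
$$\|\alpha-dF\|_Q+\sum_{\gamma\in\Sigma}\big\|F\circ\gamma^{-1}+\chi(\gamma)-F\big\|_Q\le C\|d\alpha\|_{Q'}\,.$$
\end{corollary}

\begin{proof}
Write the elements of $\Sigma^{-1}$ as words in a free basis of $\Gamma$. Let $Q_1$ be the union of $Q$ and its translates by all subwords. Let $Q_1'\supset Q_1$ be given by Proposition \ref{prop:fill}(a) for $Q_1$. Apply part (b) on the union of $Q_1'$ and its translates by the basis elements, and extend the resulting function $F$ by zero.

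For a basis element $s$ we have $d(F\circ s-F)=(\alpha-dF)-(\alpha-dF)\circ s$. By (a) there is thus a number $\chi(s)$ with $\|F\circ s-F-\chi(s)\|_{Q_1}\le C\|d\alpha\|_{Q'}$. Extend $\chi$ to a homomorphism and telescope along the words, using the invariance of $m$.
\end{proof}

\section{Finite covers}\label{sec:result}

\subsection{The main result}

\begin{theorem}\label{thm:main}
Let $S$ be a hyperbolic surface of finite area with at least one cusp and let $\eps>0$. Then there are a finite cover $S'$ of $S$, an integer $N$, a pairing $\omega\in\Omega_N$ and an orientation preserving $(1+\eps)$-bi-Lipschitz homeomorphism $S'\to S_O(\omega)$.
\end{theorem}

We list three consequences before turning to the proofs. Together with Theorem \ref{thm:KM}, the first one settles the Ehrenpreis conjecture for all hyperbolic Riemann surfaces of finite type.

\begin{corollary}\label{cor1}
Any two hyperbolic surfaces of finite area with cusps have, for every $\eps>0$, finite covers that are $(1+\eps)$-quasiconformally equivalent.
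\end{corollary}

\begin{corollary}\label{cor2}
Every closed geodesic on $S'$ has length within a factor $1+\eps$ of $2\cosh^{-1}(\mathrm{tr}(w)/2)$, where $w$ is the word of the corresponding geodesic on $S_O(\omega)$.
\end{corollary}

\begin{corollary}\label{cor3}
Let $Y$ be a compact Riemann surface and $P\subset Y$ a finite non-empty set such that $Y\setminus P$ is hyperbolic. For every $\eps>0$ some finite cover of $Y$, branched only over $P$, is $(1+\eps)$-quasiconformally equivalent to a Bely\u{\i} surface, by a map that takes the full preimage of $P$ onto the full preimage of $\{0,1,\infty\}$.
\end{corollary}

\subsection{Randomly rounded tessellations}

The following proposition provides a weight that is almost balanced. It is essential that the set $K$ and the constants $c_Q$ do not depend on the tolerance $\tau$.

\begin{proposition}\label{prop:weight}
There are a compact set $K\subset\HH^2$ and $\Gamma$-invariant measures $m=m_X$ as in Section \ref{sec:prob} with the following property. For every compact $Q\subset V$ there is $c_Q>0$ such that for every $\tau>0$ and all large $X$ one can find a label set $\cL$ containing the atoms of $m$, a weight $\nu$ and a $\Gamma$-invariant function $j:\cL\to[0,\infty)$ that satisfy:
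\begin{itemize}
\item[(a)] $\nu(T)\ge c_Q\,m(T)$ for every $\eps/2$-good triangle $T$ in $Q$.
\item[(b)] $\partial\nu(v,w)=0$ if $f(v,w)\notin\Gamma K$, and $|\partial\nu(v,w)|\le\tau\,m(v)m(w)$ otherwise.
\item[(c)] $J_v=j(v)$ on $H_v\setminus\Gamma K$, and $|J_v-j(v)|\le\tau\,m(v)$ on $H_v\cap\Gamma K$.
\item[(d)] The sum of $j(v)$ over the labels with $[v]=[q]$ is the same for all $q\in\cP$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $U_q:=\{y_q\ge y_0\}$. These horoballs cover $\HH^2$. By \eqref{eq:coord} we can fix $H\ge4y_0^{-1/2}$ so large that every good triangle whose hub meets $U_q$ has denominators at most $H/4$ at $q$. The construction also involves a parameter $\eta>0$, which is small in terms of $\eps$ and $H$. The symbol $o(1)$ refers to $X\to\infty$ with $\eta$ fixed.

\medskip\noindent\emph{Step 1: The scales.}
Let $\varphi$ be Euler's function and consider the following measures on $[1,\infty)$:
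$$Z:=\sum_{n\ge1}\varphi(n)\,\delta_n\,,\qquad Z_q:=\sum_{p\in\Gamma_q\backslash(\cP\setminus\{q\})}\delta_{\lambda(p,q)}\,.$$
They count denominators for the modular group and for $\Gamma$, respectively. As $x\to\infty$ we have $Z[1,x]\sim3x^2/\pi^2$ and, by Theorem \ref{thm:veech}, $Z_q[1,x]\sim\kappa x^2/2$. Partial summation gives
$$\int_1^Xs^{-2}\,dZ\sim\frac6{\pi^2}\log X\qquad\text{and}\qquad\int_1^Xs^{-2}\,dZ_q\sim\kappa\log X\,.$$
Define
$$A:=Z|_{[1,X]}\qquad\text{and}\qquad B_q:=Z_q|_{[1,X]}+r_qX^2\delta_X\,,$$
where the numbers $0\le r_q=o(\log X)$ are chosen so that $\int s^{-2}\,dB_q$ does not depend on $q$.

Write $*$ for multiplicative convolution. On $[1,X)$ both $A*Z_q$ and $B_q*Z$ coincide with $Z*Z_q$, so
\begin{equation}\label{eq:exact}
A*Z_q=B_q*Z\quad\text{on }[1,X)\,.
\end{equation}
Moreover, uniformly in $x\ge X/3$,
\begin{equation}\label{eq:approx}
(A*Z_q)[1,x]\ \text{ and }\ (B_q*Z)[1,x]\ \text{ both equal }\ \Big(\frac{3\kappa}{\pi^2}+o(1)\Big)x^2\log X\,.
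\end{equation}
Indeed, the first quantity is $\int Z_q[1,x/s]\,dA(s)$. For any $\ell\geq2$ the range $s>X/\ell$ contributes $O(x^2\log\ell)$, and in the remaining range $x/s\ge\ell/3$. We let $\ell$ tend to infinity slowly. The second quantity is treated in the same way, and the extra atom of $B_q$ contributes $O(r_qx^2)$.

\medskip\noindent\emph{Step 2: Labels and tessellations.}
Put $N_X:=\kappa X^4\int s^{-2}\,dA$ and
$$m:=\frac1{N_X}\sum_{p\in\cP}\sum_{n\le X}\varphi(n)\,\delta_{nX^{-2}p}\,.$$
All the scales $nX^{-2}$ are at most $1/X$. Theorem \ref{thm:veech} therefore shows that $m$ converges vaguely to the Lebesgue measure. Let $\cL$ consist of the atoms of $m$ and of the \emph{top labels} $e^{\eps k}p$, where $p\in\cP$, $k\in\ZZ$ and $X/2\le e^{\eps k}\le2X^2$. For large $X$, a given compact subset of $V$ contains no top labels, and no atoms based at a given cusp.

In Steps 2 to 5 we work at one vector $q=e_1$ from each orbit in $\cP$. Everything will be invariant under $\Gamma_q$ and is then transported by $\Gamma$.

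Let $\xi$ and $\theta$ be independent random variables with density $h(x):=\max\{0,1-|x|\}$. Let $\beta$ be the multiplicative convolution of $B_q/N_X$ with the law of $X^{-2}e^{\eps\xi}$. Let $\cF_{t,b}$ be the image of the Farey tessellation under
$$\begin{pmatrix}1&b\\0&1\end{pmatrix}\begin{pmatrix}t^{-1}&0\\0&t\end{pmatrix}.$$
It depends on $b$ only modulo $t^{-2}$. We choose $(t,b)$ according to the measure $\beta(dt)\,db$ with $0\le b<t^{-2}$. The resulting measure on tessellations is invariant under horizontal translations. Its total mass $\int t^{-2}\,d\beta$ is finite and does not depend on $q$. We use the language of probability for it, without normalizing.

The tessellation $\cF_{t,b}$ has one \emph{top vertex} $t^{-1}e_1$. In each period it has $\varphi(n)$ vertices of denominator $tn$. The intensity measure of the vertices other than the top one is thus
$$\sigma:=dz\otimes(\beta*Z)(dc)\,.$$
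A triangle at such a vertex $u_0=(a,c)$ has the form $(u_0,u_1,u_0+u_1)$ with $u_1=(a',c')$ and $ac'-a'c=1$. It is determined by $u_0$ and $c'\in\RR$. The pairs $(c,c')$ that occur are $t$ times the coprime pairs of integers, and by translation invariance each of them comes with the measure $dz$. So the intensity measure of the triangles with a marked vertex is $\sigma(du_0)\,\mu_c(dc')$, where $\mu_c$ is a convex combination of the measures
$$\frac1{\varphi(n)}\sum_{k\in\ZZ,\ \gcd(k,n)=1}\delta_{ck/n}\qquad\text{with}\qquad t=c/n\le2/X\,.$$
By M\"obius inversion, an interval $I$ contains $|I|\varphi(n)/(nt)$ of the points $tk$, up to an error of at most the number of divisors of $n$. That number is $O(\varphi(n)n^{-1/2})$. Hence, uniformly in $I$ and in $c\le H$,
\begin{equation}\label{eq:moebius}
c\,\mu_c(I)=|I|+O(X^{-1/2})\,.
\end{equation}

\medskip\noindent\emph{Step 3: Coupling labels to vertices.}
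For a vector $v$ with positive denominator define the random vector
$$\hat v:=e^{\eps\xi}v+\eta\theta e_1\,.$$
The image of the Lebesgue measure under $v\mapsto\hat v$ is $a_\eps$ times the Lebesgue measure, where $a_\eps:=\EE[e^{-2\eps\xi}]$. Let $k(v,\cdot)$ be the Lebesgue density of $\hat v$, divided by $a_\eps$. It is a continuous function of both variables on $\{c>0\}$.

Let $\hat m$ be the image of $m|_{\{c>0\}}$ under $v\mapsto\hat v$. It has a continuous density $g(z,c)$ with respect to $dz\,dc$, of period $1$ in $z$. Put $\bar g(c):=\int_0^1g(z,c)\,dz$. We claim that
\begin{equation}\label{eq:flat}
g(z,c)/\bar g(c)\to1\quad\text{uniformly on }\{c\le2H,\ \bar g(c)>0\}\,.
\end{equation}
Each $\Gamma_q$-orbit of atoms contributes to $g(\cdot,c)$ a multiple of $\sum_{n\in\ZZ}\frac c\eta h\big(c(z-z_0-n)/\eta\big)$. This Riemann sum is $1+O(c/\eta)$, which deals with small $c$. For $c$ bounded away from zero, vague convergence of $m$ gives $g(z,c)\to a_\eps c$ uniformly. This proves \eqref{eq:flat}.

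The measures $\bar g(c)\,dc$ and $\beta*Z$ are the convolutions of the law of $X^{-2}e^{\eps\xi}$ with $A*Z_q/N_X$ and with $B_q*Z/N_X$. Neither has atoms. By \eqref{eq:exact} they agree on $(0,1/(2X)]$. By \eqref{eq:approx} both give the interval $(0,c]$ the mass $(a_\eps/2+o(1))c^2$, uniformly in $c\ge1/(2X)$. Let $\vartheta$ be the identity on $(0,1/(2X)]$ and the monotone rearrangement from the first measure to the second beyond this interval. Then $\vartheta(c)/c\to1$ uniformly in $c$. In the coordinates $(z,c)$ define, wherever $\bar g(c)>0$,
$$\Theta(z,c):=\Big(\int_0^z\frac{g(s,c)}{\bar g(c)}\,ds,\ \vartheta(c)\Big).$$
This map commutes with $\gamma_q$ and carries $\hat m$ exactly to $\sigma$. By \eqref{eq:flat}, its first component is $o(1)$-close to $z$ in the $C^1$ norm with respect to $z$, uniformly for $c\le2H$.

Choosing $v$ according to $m$ and setting $u=\Theta(\hat v)$ now gives a coupling of $m|_{\{c>0\}}$ and $\sigma$. Let $\Pi(u,\cdot)$ be the conditional law of $v$ given $u$, so that
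\begin{equation}\label{eq:coupling}
\sigma(du)\,\Pi(u,v)=m(v)\,\mathbb{P}[\Theta(\hat v)\in du]\,.
\end{equation}

\medskip\noindent\emph{Step 4: Rounding.}
Given $\cF_{t,b}$, replace each vertex $u$ other than the top one by an atom drawn from $\Pi(u,\cdot)$, independently for different vertices. Replace the top vertex by the top label $e^{\eps k}e_1$, where $k$ is the integer nearest to $-\eps^{-1}\log t$. Retain only the triangles whose three vertices had denominators at most $H$ before rounding. Let $\nu_q(T)$ be the expected number of retained triangles that are rounded to $T$.

Rounding a vertex of denominator $0<c\le H$ changes $\log c$ by at most $\eps+o(1)$ and moves the base point by at most $(\eta+o(1))/c$. Adjacent vertices of denominators $c,c'>0$ have base points at distance $1/(cc')$. The difference of these base points therefore changes by a relative amount of at most $2H\eta+o(1)$. By \eqref{eq:coord}, every retained triangle keeps its orientation and becomes good. This includes the triangles at the top vertex. So $\nu_q$ is a $\Gamma_q$-invariant function on $\cT$.

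For an atom $v$ put $j(v):=m(v)$. For a top label $v$ based at $[q]$ let $j(v)$ be the measure of the set of tessellations whose top vertex is rounded to $v$. Then (d) holds, because $\int t^{-2}\,d\beta$ does not depend on $q$. We claim that
\begin{equation}\label{eq:local}
\partial\nu_q(v,w)=0\ \text{ if }f(v,w)\in U_q\,,\qquad\text{and the flow of $\nu_q$ equals $j(v)$ on }H_v\cap U_q\,.
\end{equation}
For the first claim, note that $v$ and $w$ have denominators at most $H/4$. An edge of $\cF_{t,b}$ that is rounded to $(v,w)$ then has denominators at most $H/3$. Both triangles along it are retained, and they contribute with opposite signs.

For the second claim, let $v$ be an atom and $\zeta\in H_v\cap U_q$. Then $v$ is not based at $[q]$, since the horocycles of such atoms lie outside $U_q$ for large $X$. The denominator of $v$ is at most $y_0^{-1/2}\le H/4$. Consider a vertex $u$ that is rounded to $v$. The parameters $c'$ of its neighbours form an arithmetic progression with step at most $H/3$. The retained triangles at $u$ thus form a chain that runs from $c'\le-2H/3$ to $c'\ge2H/3$.

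After rounding, the corners of this chain tile an arc of $H_v$. By \eqref{eq:coord}, the endpoints of the arc lie outside $U_q$ and on opposite sides of the highest point of $H_v$. So $\zeta$ is covered exactly once. By \eqref{eq:coupling}, the expected number of vertices that are rounded to $v$ is $m(v)$, which gives the claim for atoms.

A top label whose horocycle meets $U_q$ is based at $[q]$. All triangles at the top vertex are retained, and their corners tile the whole horocycle. This proves \eqref{eq:local}.

\medskip\noindent\emph{Step 5: A local limit theorem.}
We show that there is a continuous $G$-invariant function $\Phi$ on the space of triangles, independent of $q$ and positive on the $\eps/2$-good triangles, such that for every compact $Q\subset V$
\begin{equation}\label{eq:llt}
\lim_{\eta\to0}\ \limsup_{X\to\infty}\ \sup_T\Big|\frac{\nu_q(T)}{m(T)}-\Phi(T)\Big|=0\,.
\end{equation}
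The supremum is over the good triangles of atoms in $Q$ with denominators at most $H/4$.

Write $T=(v_0,v_1,v_2)$, where $v_0$ has the smallest denominator. This denominator may be arbitrarily small. Those of $v_1$ and $v_2$ are bounded below in terms of $Q$, because $T$ is good.

Let $k_X(v,\cdot)$ be the density of $\Theta(\hat v)$ with respect to $\sigma$. It equals the density of $\hat v$ with respect to $\hat m$, composed with $\Theta^{-1}$. By Step 3, $k_X(v_i,\cdot)=k(v_i,\cdot)+o(1)$ uniformly for $i=1,2$, and these functions are supported in a fixed compact subset of $\{c>0\}$. The restriction to retained triangles plays no role for our $T$. So \eqref{eq:coupling} and Step 2 give
\begin{equation}\label{eq:density}
\frac{\nu_q(T)}{m(T)}=\EE\int k_X(v_1,u_1)\,k_X(v_2,u_0+u_1)\,\mu_c(dc')\,,
\end{equation}
where $u_0=(a,c)=\Theta(\hat v_0)$ and $u_1=(a',c')$ with $ac'-a'c=1$.

Write $v_0=(a_0,c_0)$ and condition on the variable $\xi$ in $\hat v_0$. Then $c=(1+o(1))e^{\eps\xi}c_0$ is fixed. By the $C^1$ estimate for $\Theta$, the variable $a$ has density $\eta^{-1}h\big((a-e^{\eps\xi}a_0)/\eta\big)+o(1)$. On the support of the integrand, $a'$ and $c'$ are bounded and $|c'|$ is bounded below. For fixed $c'$ we substitute $a=(1+a'c)/c'$, so that $da=c\,da'/|c'|$. Up to $o(1)$, the conditional expectation in \eqref{eq:density} becomes
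$$\int\bigg(\int\frac1\eta\,h\Big(\frac{a-e^{\eps\xi}a_0}{\eta}\Big)\,k(v_1,u_1)\,k(v_2,u_0+u_1)\,\frac{da'}{|c'|}\bigg)\,c\,\mu_c(dc')\,.$$
The inner integral is uniformly continuous in $(c,c')$, including at $c=0$, and this is uniform in $T$ and $\xi$. By \eqref{eq:moebius} we may therefore replace $c\,\mu_c(dc')$ by $dc'$, and then $c$ by $e^{\eps\xi}c_0$. Undoing the substitution, we find that \eqref{eq:density} equals $\Phi_\eta(T)+o(1)$ uniformly in $T$, where
$$\Phi_\eta(T):=\EE\int k(v_1,u_1)\,k(v_2,u_0+u_1)\,\frac{dc'}{c}\qquad\text{with}\qquad u_0=(a,c)=\hat v_0\,.$$

The measure $a_\eps\,du_0\,dc'/c$ is a Haar measure on $G$, and its normalization does not depend on $q$. By Fubini's theorem, $\Phi_\eta$ is the Lebesgue density of the following measure on triples. Choose $g\in G$ according to this Haar measure, and replace each vertex $u_i$ of $gT_0$ by
$$e^{-\eps\xi_i}(u_i-\eta\theta_ie_1)\,.$$
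Here the variables are independent, $\theta_i$ has density $h$, and $\xi_i$ has density $a_\eps^{-1}e^{-2\eps\xi}h(\xi)$.

For $\eta=0$ the map $(g,\xi_0,\xi_1,\xi_2)\mapsto T$ is a $G$-equivariant diffeomorphism onto the space of marked triangles. The corresponding density $\Phi:=\Phi_0$ is continuous and $G$-invariant, and it is positive where all $|\xi_i|<1$. The last condition holds for $\eps/2$-good triangles, which have $|\xi_i|\le3/4$. For fixed $\theta_i$ and $\eta\to0$, the perturbed map converges to this diffeomorphism in $C^1$ on compact sets, uniformly in the $\theta_i$. Hence $\Phi_\eta\to\Phi$ uniformly on compact sets of triangles, and \eqref{eq:llt} follows.

\medskip\noindent\emph{Step 6: Patching.}
For each $T\in\cT$ choose a point $\zeta_T$ in its hub and a vector $q(T)\in\cP$ that maximizes $y_q(\zeta_T)$. We make both choices $\Gamma$-equivariantly. Define
$$\nu(T):=\nu_{q(T)}(T)\,.$$
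This is a weight. Let $K$ be a compact set with $\Gamma K=\{\max_qy_q\le e^2\}$.

The hub of $T$ meets $U_{q(T)}$, so \eqref{eq:llt} applies to $\nu_{q(T)}(T)$. Only finitely many of the horoballs $U_q$ meet a given compact set. Hence (a) holds for small $\eta$ and large $X$, with $c_Q$ equal to half the minimum of $\Phi$ on the $\eps/2$-good triangles.

For (b) and (c), let $\zeta$ be the foot $f(v,w)$ or a point of $H_v$, and let $q$ maximize $y_q(\zeta)$. Only triangles whose hub contains $\zeta$ contribute to $\partial\nu(v,w)$ or to $J_v(\zeta)$. If $\zeta\notin\Gamma K$, all of them have $y_q(\zeta_T)>1$ and hence $q(T)=q$. So \eqref{eq:local} gives the two exact statements.

Otherwise we may assume that $\zeta\in K$. The triangles in question then have their vertices in a fixed compact set, of bounded $m$-mass. Their hubs meet both $U_q$ and $U_{q(T)}$. By \eqref{eq:llt}, the ratio $|\nu(T)-\nu_q(T)|/m(T)$ is uniformly as small as we please, if $\eta$ is small and $X$ is large. Summing over the remaining vertices of $T$ and using \eqref{eq:local} gives the two inequalities.
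\end{proof}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\eps$ is arbitrary, Lemma \ref{lem:glue} reduces the theorem to finding a label set with a non-zero balanced weight. We first fix the constants.

Let $K$ and $m$ be as in Proposition \ref{prop:weight}, and let $K^+$ be the closed $1$-neighbourhood of $K$. Choose a smooth function $\rho\ge0$ on $\HH^2$ such that the translates of its support are locally finite and $\sum_{\gamma\in\Gamma}\rho\circ\gamma^{-1}=1$. Let $\Sigma$ be the finite set of $\gamma$ for which the support of $\rho\circ\gamma^{-1}$ meets $K^+$. Let $Q$ be the compact set of vectors whose horocycle meets $K^+$, and let $Q'$ be given by Corollary \ref{cor:fill}.

Apply Proposition \ref{prop:weight} to $Q'$, with a tolerance $\tau$ to be chosen at the end and with $X$ large. Below, $C$ denotes constants that may depend on $S$ and $\eps$, but not on $\tau$ or $X$.

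Suppose that $\cL$ carries no non-zero balanced weight. Lemma \ref{lem:gordan} provides a $\Gamma$-invariant cochain $\alpha$ with $d\alpha>0$ on $\cT$. Put
$$D:=\sum_{T\in\Gamma\backslash\cT}\nu(T)\,d\alpha(T)>0\,.$$
Each orbit contains a bounded number of good triangles with vertices in $Q'$, because $\Gamma$ acts properly on $\HH^2$. Proposition \ref{prop:weight}(a) thus gives $\|d\alpha\|_{Q'}\le CD$. By Corollary \ref{cor:fill} there are a function $F$ and a homomorphism $\chi$ with
\begin{equation}\label{eq:small}
\|\alpha-dF\|_Q+\|E\|_Q\le CD\,,\qquad\text{where}\qquad E(v):=\sum_{\gamma\in\Sigma}\big|F(\gamma^{-1}v)+\chi(\gamma)-F(v)\big|\,.
\end{equation}

For each label $v$ define a smooth function on $H_v$ by
$$F_v(\zeta):=\sum_{\gamma\in\Gamma}\rho(\gamma^{-1}\zeta)\,\big(F(\gamma^{-1}v)+\chi(\gamma)\big)\,.$$
Then $F_{\gamma v}(\gamma\zeta)=F_v(\zeta)+\chi(\gamma)$. Its derivative $F_v'$ with respect to arc length is therefore $\Gamma$-invariant. If $[v]=[q]$, the integral of $F_v'$ over $\Gamma_q\backslash H_v$ equals $\chi(\gamma_q)$. Since the functions $\rho\circ\gamma^{-1}$ sum to $1$, we also have
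\begin{equation}\label{eq:Fv}
|F_v-F(v)|+|F_v'|\le CE(v)\qquad\text{on }H_v\cap K^+.
\end{equation}

Next, define a $\Gamma$-invariant cochain on $\cE$ by
$$\psi(v,w):=\alpha(v,w)-F_w\big(f(w,v)\big)+F_v\big(f(v,w)\big)\,.$$
For a triangle $T$, the difference $d\alpha(T)-d\psi(T)$ is the sum of the integrals of $F_{v_i}'$ over its three corners. We multiply by $\nu(T)$, sum over the orbits and apply \eqref{eq:stokes} to $\psi$. This gives
\begin{equation}\label{eq:D}
D=\frac12\sum_{e\in\Gamma\backslash\cE}\partial\nu(e)\,\psi(e)+\sum_{v\in\Gamma\backslash\cL}\int_{\Gamma_v\backslash H_v}J_v\,F_v'\,.
\end{equation}

Consider the first sum. By Proposition \ref{prop:weight}(b), each orbit that contributes has a representative $(v,w)$ with $f(v,w)\in K$. Both feet then lie in $K^+$, and \eqref{eq:Fv} yields
$$|\psi(v,w)|\le|\alpha(v,w)-dF(v,w)|+CE(v)+CE(w)\,.$$
By (b) and \eqref{eq:small}, the first sum is at most $C\tau D$.

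In the second sum we write $J_v=j(v)+(J_v-j(v))$. The constant parts contribute
$$\sum_{q\in\Gamma\backslash\cP}\chi(\gamma_q)\sum_{[v]=[q]}j(v)=0\,,$$
by Proposition \ref{prop:weight}(d) and \eqref{eq:periph}. By (c), the remaining parts contribute at most
$$\tau\sum_{v\in Q}m(v)\int_{H_v\cap K}|F_v'|\le C\tau\|E\|_Q\le C\tau D\,.$$
Here we used \eqref{eq:Fv}, \eqref{eq:small} and the fact that $H_v\cap K$ has bounded length.

Altogether, \eqref{eq:D} gives $0<D\le C\tau D$. This is impossible for $\tau<1/C$. So $\cL$ carries a non-zero balanced weight, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{thm:main}, the two surfaces have finite covers that are $(1+\eps)$-bi-Lipschitz to $\Lambda_1\backslash\HH^2$ and $\Lambda_2\backslash\HH^2$, where $\Lambda_1$ and $\Lambda_2$ have finite index in $\PSL_2(\ZZ)$. Lift both maps to the covers that correspond to $\Lambda_1\cap\Lambda_2$, and compose one with the inverse of the other. The result preserves orientation and is $(1+\eps)^2$-bi-Lipschitz, hence $(1+\eps)^4$-quasiconformal. Since $\eps$ is arbitrary, this suffices.
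\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
A $(1+\eps)$-bi-Lipschitz homeomorphism changes the infimal length in each free homotopy class by a factor of at most $1+\eps$. On $S_O(\omega)$, the geodesic with word $w$ has length $2\cosh^{-1}(\mathrm{tr}(w)/2)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Apply Corollary \ref{cor1} to $Y\setminus P$ and to the Riemann sphere punctured at $0$, $1$ and $\infty$. The covering maps and the quasiconformal map all extend across the punctures.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Belyi} G.~V. Bely\u{\i}, On Galois extensions of a maximal cyclotomic field, \emph{Math. USSR Izv.} 14 (1980), 247--256.

\bibitem{Bowen} L. Bowen, Free groups in lattices, \emph{Geom. Topol.} 13 (2009), 3021--3054.

\bibitem{BM} R. Brooks and E. Makover, Random construction of Riemann surfaces, \emph{J. Differential Geom.} 68 (2004), 121--157.

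\bibitem{BNRW} C. Burrin, A. Nevo, R. R\"uhr and B. Weiss, Effective counting for discrete lattice orbits in the plane via Eisenstein series, \emph{Enseign. Math.} 66 (2020), 259--304.

\bibitem{Ehrenpreis} L. Ehrenpreis, Cohomology with bounds, in \emph{Symposia Mathematica IV}, Academic Press, 1970, 389--395.

\bibitem{FKM} A. Fletcher, J. Kahn and V. Markovic, The moduli space of Riemann surfaces of large genus, \emph{Geom. Funct. Anal.} 23 (2013), 867--887.

\bibitem{Gromov} M. Gromov, Singularities, expanders and topology of maps. Part 2, \emph{Geom. Funct. Anal.} 20 (2010), 416--526.

\bibitem{GPY} L. Guth, H. Parlier and R. Young, Pants decompositions of random surfaces, \emph{Geom. Funct. Anal.} 21 (2011), 1069--1090.

\bibitem{KM08} J. Kahn and V. Markovic, Random ideal triangulations and the Weil-Petersson distance between finite degree covers of punctured Riemann surfaces, arXiv:0806.2304.

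\bibitem{KM15} J. Kahn and V. Markovic, The good pants homology and the Ehrenpreis conjecture, \emph{Ann. of Math.} 182 (2015), 1--72.

\bibitem{KW} J. Kahn and A. Wright, Nearly Fuchsian surface subgroups of finite covolume Kleinian groups, \emph{Duke Math. J.} 170 (2021), 503--573.

\bibitem{Leighton} F.~T. Leighton, Finite common coverings of graphs, \emph{J. Combin. Theory Ser. B} 33 (1982), 231--238.

\bibitem{LM} N. Linial and R. Meshulam, Homological connectivity of random 2-complexes, \emph{Combinatorica} 26 (2006), 475--487.

\bibitem{LiuPetri} M. Liu and B. Petri, Random surfaces with large systoles, arXiv:2312.11428.

\bibitem{Penner} R.~C. Penner, The decorated Teichm\"uller space of punctured surfaces, \emph{Comm. Math. Phys.} 113 (1987), 299--339.

\bibitem{PS} R.~C. Penner and D. \v{S}ari\'c, Teichm\"uller theory of the punctured solenoid, \emph{Geom. Dedicata} 132 (2008), 179--212.

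\bibitem{Petri} B. Petri, Random regular graphs and the systole of a random surface, \emph{J. Topol.} 10 (2017), 211--267.

\bibitem{PetriSurvey} B. Petri, Bass notes of random hyperbolic surfaces of large genus, S\'eminaire Bourbaki, Exp. 1255, arXiv:2607.06331.

\bibitem{PT} B. Petri and C. Th\"ale, Poisson approximation of the length spectrum of random surfaces, \emph{Indiana Univ. Math. J.} 67 (2018), 1115--1141.

\bibitem{Schrijver} A. Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, 1986.

\bibitem{Veech} W.~A. Veech, Siegel measures, \emph{Ann. of Math.} 148 (1998), 895--944.

\end{thebibliography}

\end{document}
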